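# Barrett–Crane–Yetter vertices at roots of unity and the volume conjecture for polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yetter constructed topological vertices of every valence for U_q(sl₂)⊗U_{q⁻¹}(sl₂). For large labels they are singular at roots of unity. We extend his theorem to these roots of unity and compute the vertex in closed form, for every valence, when all labels are maximal. We prove that the resulting invariant of every polyhedral graph grows at the rate given by hyperbolic volume. The same method proves the volume conjecture for hyperideal polyhedra of Costantino, Guéritaud and van der Veen.

## 1. Introduction

Labels are twice the spins. Put q=A² and [k]=(q^k−q^{−k})/(q−q^{−1}). Write ζ^t=e^{iπt/N} and ω=ζ². The symbols ⟨Γ⟩, Δ_n and θ are those of Kauffman–Lins [KL]. A plane graph has 𝗏 vertices, 𝖾 edges and 𝖿 faces. It is *polyhedral* if it is the 1-skeleton of a convex 3-polytope.

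### Previous results

Yetter defines a d-valent vertex as a sum over labellings of a trivalent tree, with weights ∏Δ/∏θ. His main theorem [Y, Theorems 3.3–3.4] says that this sum is independent of the tree and absorbs braidings and rotations. It gives invariants 𝒢_n[Γ](q) of spatial graphs with all edges labelled n. They were found independently by Yokota [Yo].

At q=ζ the denominators θ vanish for large labels. The versions in [Yo, BGM] truncate the sum, which excludes the label N−1 used in Kashaev's volume conjecture. Mizusawa and Murakami [MM] proved an analogue of Yetter's theorem for non-integral weights. They conjectured a relation with volume and tested it numerically on pyramids.

The best volume theorems I know for these graph invariants are the following.

- At q=ζ, the volume conjectures of van der Veen [V] and of Costantino–Guéritaud–van der Veen [CGV] hold for trivalent graphs obtained from the tetrahedron by repeatedly replacing a vertex by a triangle [Co, V, CGV]. This family does not contain the cube.
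- At the different root q=e^{2πi/r}, Belletti [Be] proved an analogue of Theorem B below for graphs generated by that move and its dual. See also [BY].

### Results

Let W=V_{n₁}⊗⋯⊗V_{n_d}. Reflecting the diagram of the q⁻¹ factor identifies a vertex with an element of Hom(1,W)⊗Hom(W,1)⊂End(W). A family of such elements R_W is *topological* if bR_Wb⁻¹=R_{W′} for every framed braid b:W→W′. Write E^{(k)}=E^k/[k]! and F^{(k)}=F^k/[k]!.

**Theorem A.**

1. Yetter's d-vertex is
$$P=\sum_{k\ge0}\frac{(-1)^k}{[k+1]}F^{(k)}E^{(k)}\,1_0 ,$$
where 1₀ is the projection onto weight zero. Its pole at q=ζ is therefore at most simple, for all valences and labels.
2. Let N≥3 be odd, and let the labels be even and at most N−1. At q=ζ, let 1_{K=1} be the projection onto the eigenspace K=1. Then
$$R=F^{(N-1)}E^{(N-1)}\,1_{K=1}$$
is a topological vertex for every d. If Σn_i<4N−2, and in particular if d≤4, then R=lim_{q→ζ}[N]P.
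3. With all labels N−1, the vertex R defines an invariant 𝒴_N(Γ) of connected spatial graphs of arbitrary valence. If all valences are at most 4, then
$$\mathcal Y_N(\Gamma)=\lim_{q\to\zeta}[N]^{\mathsf v-2}\,\mathcal G_{N-1}[\Gamma](q).$$

Theorem A follows from standard algebra: P is the quantum extremal projector of Tolstoy, and R is the integral of the small quantum group. The main new step is the closed formula for R in Proposition 3. It leads to the next theorem.

For a polyhedral graph Γ, let Q_Γ be the right-angled ideal hyperbolic polyhedron given by the Koebe–Andreev–Thurston theorem. Its faces correspond to the vertices and faces of Γ. Its edges correspond to the *corners* of Γ, meaning the incident vertex–face pairs. Its ideal vertices correspond to the edges of Γ.

**Theorem B.** For every polyhedral graph Γ, as N→∞ through odd integers,
$$\frac{\pi}{2N}\log|\mathcal Y_N(\Gamma)|=\operatorname{Vol}(Q_\Gamma)+O\!\left(\frac{\log N}{N}\right).$$

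For trivalent graphs we can also vary the angles. Let 𝒫⊂ℝ³ be a convex polytope with trivalent 1-skeleton Γ. Assume that its vertices lie outside the closed Klein ball and that its edges meet that ball. Let α_e∈[0,π) be its interior dihedral angles, and let 𝒫^{tr} be its truncation by the polar planes of the vertices.

Put ⟨Γ⟩^U=⟨Γ⟩/∏_v√θ_v. Its square is Yetter's invariant of the labelled graph. Let ev_N denote the leading Laurent coefficient at A=e^{iπ/2N}.

**Theorem C.** Let n_e=n_e(N)≥N−1 be admissible labels with πn_e/N→π+α_e. Then
$$\lim_{N\to\infty}\frac{\pi}{N}\log\left|\operatorname{ev}_N\langle\Gamma\rangle^U\right|=\operatorname{Vol}(\mathcal P^{tr}).$$

The choice n_e=2⌊N(π+α_e)/2π⌋ gives the Volume Conjecture for polyhedra of [CGV], tangent edges included.

I make no claim about the root e^{2πi/r}. For valence 5 or more, Theorem B concerns R, which need not equal lim[N]P.

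Both proofs turn the invariant, by a finite Fourier transform, into a sum over nonnegative integer angles subject to congruences. Euler's formula then forces the relevant congruences to be equalities. The angles discretize the variational principle of Rivin [R] and Bobenko–Springborn [BS]. A related link between lattice models and circle patterns appears in [BMS].

## 2. Two lemmas

The symbol ≐ means equality up to a factor of modulus one that does not depend on the summation variables or matrix indices.

Let Λ(t)=−∫₀^t log|2 sin u| du. For 0≤k≤N−1 put s(k)=∏_{j=1}^k 2sin(πj/N). Then s(k)s(N−1−k)=N. Comparing the sum with the integral gives, uniformly in k,
$$\log s(k)=-\frac N\pi\,\Lambda\!\left(\frac{\pi k}{N-1}\right)+O(\log N).\tag{1}$$

For 0≤ν≤N−1 and y∈ν/2+ℤ, define
$$B_\nu(y)=\sum_{\substack{a,b\ge0\\a+b=N-1-\nu}}\frac{\zeta^{(a-b)y}}{s(a)s(b)}.\tag{2}$$

**Lemma 1.** We have B_ν(y+N)=(−1)^{N−1−ν}B_ν(y), and
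$$B_\nu(y)=\begin{cases}\dfrac{s(\nu)}{s(\nu/2+y)\,s(\nu/2-y)}&|y|\le\nu/2,\\[2mm]0&\nu/2<|y|<N-\nu/2.\end{cases}$$

*Proof.* The first claim is immediate. Put μ=N−1−ν and k=y+ν/2. The q-binomial theorem gives
$$s(\mu)B_\nu(y)=\prod_{l=1}^{\mu}2\cos\frac{\pi(y+l-\frac{\mu+1}2)}N=\prod_{l=1}^\mu2\sin\frac{\pi(k+l)}N .$$
For 0≤k≤ν this equals s(k+μ)/s(k)=N/(s(k)s(ν−k)). It vanishes for −μ≤k<0 and for ν<k<N. ∎

Let Q be a convex ideal polyhedron with interior dihedral angles μ_ε, and place one vertex at ∞. Call the faces through ∞ *vertical* and the others *finite*.

An *angle system* assigns a number ψ_{ε,x}≥0 to each edge ε not ending at ∞ and each face x adjacent to ε, subject to two conditions:

- the two numbers at ε sum to μ_ε;
- the numbers at x sum to π if x is finite, and to 0 if x is vertical.

**Lemma 2** (after [R, BS]). The function ΣΛ(ψ_{ε,x}) has a unique maximizer ψ* among angle systems. The maximum is Vol(Q), and ψ*_{ε,x}>0 whenever x is finite.

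*Proof.* The finite faces project to cyclic polygons that tile a convex polygon. Let ψ*_{ε,x} be half the angle of the arc that ε cuts off from the circumcircle of x. These numbers sum to π at x. They are the dihedral angles at the base of the cone from ∞ over x, so they form an angle system.

Triangulate x and apply Milnor's formula for ideal tetrahedra. Each diagonal contributes Λ(t)+Λ(π−t)=0. So the cone has volume Σ_εΛ(ψ*_{ε,x}), and the value at ψ* is Vol(Q).

Let ρ_x be the circumradius of x and ℓ_ε the Euclidean length of ε. Then ℓ_ε=2ρ_x sin ψ*_{ε,x}, so Λ′(ψ*_{ε,x})=log ρ_x−log ℓ_ε. A difference of two angle systems is supported on edges between finite faces, and it sums to zero at every edge and face. Hence ψ* is a critical point. Finally,
$$\Lambda(t)+\Lambda(\mu-t)\ \text{ is strictly concave on }[0,\mu]\ \text{ for }0<\mu<\pi,\tag{3}$$
because its second derivative is −sin μ/(sin t sin(μ−t)). ∎

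## 3. Proof of Theorem A

**Part 1.** The labellings of a trivalent tree form an orthogonal basis of Hom(1,W), with square norms ∏θ/∏Δ. Yetter's vertex is therefore the projection of W onto its invariants.

On the zero weight space of a summand V_{2j}, the operator F^{(k)}E^{(k)} acts by ${j\brack k}{j+k\brack k}$. So P acts by 1 if j=0. If j≥1, it acts by
$$\frac1{[j]}\sum_k(-1)^k{j\brack k}{j+k\brack j-1}=0.$$
The vanishing follows from the q-binomial theorem, since the last factor is a combination of the powers q^{lk} with l=1−j,3−j,…,j−1. Thus P is the same projection.

Divided powers have Laurent polynomial entries in Lusztig's integral bases, and [k+1] has only simple zeros. This bounds the pole.

**Part 2.** At q=ζ the modules in question satisfy E^N=F^N=0 and K^N=1. After replacing F by −F, they are modules over the small quantum group 𝔲 at the primitive Nth root of unity
$$p=-\zeta .$$
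This is a unimodular ribbon Hopf algebra. On even labels its diagram calculus is the specialization of the generic one.

On the eigenspace K=1 we have F^kE^k=E^kF^k, since both are the same polynomial in the Casimir element. Hence ER=FR=RE=RF=0 and KR=RK=R. So R lies in Hom_𝔲(1,W)⊗Hom_𝔲(W,1). It is the action of an element of 𝔲, so it commutes with all module maps. In particular it is topological.

Suppose that Σn_i<4N−2. Then E^{(k)}1₀=0 for k≥2N−1, so lim[N]P=F^{(N−1)}E^{(N−1)}1₀. The other weights with K=1 are 2jN with j≠0. Their weight spaces are killed by E^{N−1} if j>0 and by F^{N−1} if j<0. So the limit is R.

**Part 3.** The module S=V_{N−1} is simple and projective. A finite-dimensional unimodular ribbon Hopf algebra has a nondegenerate modified trace on its projective modules [BBG]. Consequently, if an S-labelled edge of a closed ribbon graph is cut open, the resulting scalar in End(S) is an isotopy invariant, independent of the chosen edge [GPT].

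Draw Γ with the legs of every vertex pointing up, and cut one edge. Take this diagram together with its reflection in a horizontal line. At each vertex write R=Σt_a⊗t^a, and insert t_a in the first diagram and t^a in the second. Define 𝒴_N(Γ) to be the sum of the products of the two scalars.

Strands slide past vertices because the t_a and t^a are module maps. Curls cancel between the two diagrams. Twisting or rotating the legs of a vertex conjugates R by a framed braid. These moves generate isotopy of spatial graphs, together with the framed Reidemeister moves, so 𝒴_N is an invariant.

For generic q, the same construction with P gives 𝒢_{N−1}/[N]². Cups, caps and crossings on V_{N−1} are regular at ζ, so the limit formula follows from part 2. ∎

## 4. The vertex in closed form

In §§4–5, N is odd. Realize S with basis u_m, m∈ℤ/N, by setting
$$Ku_m=\omega^mu_m,\qquad \mathcal Eu_m=(1-p^{2m+1})u_{m+1},\qquad \mathcal Fu_m=(1-p^{2m-1})u_{m-1}.$$
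Then E=𝓔/(ζ−ζ⁻¹) and F=−ζ𝓕K⁻¹/(ζ−ζ⁻¹) satisfy the relations of U_ζ(sl₂).

The coproducts are 𝓔⊗1+K⊗𝓔 and 𝓕⊗1+K⊗𝓕. So 𝓕 is the transpose of 𝓔 on S^{⊗d}. The entry R(m,m′) vanishes unless Σm_i=Σm′_i=0 in ℤ/N. In that case
$$R(m,m')\doteq N^{-2}\,(\mathcal E^{N-1}u_m)\cdot(\mathcal E^{N-1}u_{m'}),\tag{4}$$
where the dot is the standard bilinear product.

Write m_i=h_i−h_{i−1} with h₀=h_d, and similarly for m′. Put κ(h)=h₁+⋯+h_{d−1}−h_d. For a∈ℤ^d put |a|=Σa_i and σ_i(a)=a_i+2Σ_{j<i}a_j.

**Proposition 3.** For every d≥2,
$$p^{\kappa(h)+\kappa(h')}R(m,m')\doteq\sum_{\varphi,\varphi'}\omega^{-\varphi\cdot h-\varphi'\cdot h'}\sum_{z\in\mathbb Z/N}\ \prod_{i=1}^d\frac{B_{\nu_i}(z+w_i)}{s(\varphi_i)s(\varphi'_i)} .$$
Here ν=φ+φ′ and w_i=σ_i(φ−φ′)/2. The outer sum runs over φ,φ′∈ℤ_{≥0}^d with
$$\nu_i\le N-1,\qquad|\nu|=(d-2)(N-1),\qquad|\varphi|\equiv|\varphi'|\pmod N.\tag{5}$$

The product is N-periodic in z by Lemma 1, because Σ(N−1−ν_i) is even.

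*Proof.* **Step 1: expand 𝓔^{N−1}.** Identify u_m with the function x^m on d-tuples of Nth roots of unity. Let X_i be multiplication by x_i, and put X₀=X_{d+1}=0. Let L_i=K₁⋯K_i and L₀=1. Then
$$\mathcal E=\sum_{i=1}^dX_i(L_{i-1}-pL_i)=\sum_{i=0}^dA_i,\qquad A_i=(X_{i+1}-pX_i)L_i .$$
We have A_jA_i=ωA_iA_j for i<j, and
$$A_i^a=\prod_{l=0}^{a-1}(X_{i+1}-p^{2l+1}X_i)\,L_i^a .$$

Expand 𝓔^{N−1} by the ω-multinomial theorem. Write (ω)_a=∏_{j=1}^a(1−ω^j), so that (ω)_{N−1}=N. Since L_d=1 on x^m, the factors i=0 and i=d combine by the ω-binomial theorem into one factor of the same form as the others. With x_{d+1}=x₁, we get
$$\frac1N\mathcal E^{N-1}x^m=x^m\sum_{|a|=N-1}\ \prod_{i=1}^d\frac{\omega^{a_i(h_i-h_d)}}{(\omega)_{a_i}}\prod_{l=0}^{a_i-1}(x_{i+1}-p^{2l+1}x_i).\tag{6}$$

**Step 2: evaluate.** Take x₁=1, and define r_i∈{0,…,N−1} by x_{i+1}=p^{2r_i+1}x_i. Such points x correspond bijectively to the vectors r with 2|r|+d≡0 mod N. The point x⁻¹ corresponds to the vector with entries N−1−r_i. We have
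$$\frac1{(\omega)_{a_i}}\prod_{l=0}^{a_i-1}(x_{i+1}-p^{2l+1}x_i)=x_{i+1}^{a_i}\,p^{-a_i}\zeta^{-r_ia_i}{r_i\brack a_i}=p^{(i-1)a_i}\zeta^{a_i\sigma_i(r)}{r_i\brack a_i}.$$
This vanishes unless φ_i=r_i−a_i is nonnegative.

The sum Σa_iσ_i(a)=(N−1)² is constant. Since |a|=N−1, we also have
$$x^m\,\omega^{\sum a_i(h_i-h_d)}=\omega^{-\varphi\cdot h}\,p^{-\kappa(h)}.$$
So (6) becomes
$$\frac{p^{\kappa(h)}}N(\mathcal E^{N-1}u_m)(x)\doteq\sum_{\substack{a+\varphi=r\\|a|=N-1}}\omega^{-\varphi\cdot h}\prod_i\frac{p^{ia_i}\zeta^{a_i\sigma_i(\varphi)}s(r_i)}{s(a_i)s(\varphi_i)}.\tag{7}$$

**Step 3: take the product.** For two functions homogeneous of the same degree, g·g′=N^{1−d}Σ_{x₁=1}g(x)g′(x⁻¹). Insert (7) twice into (4). Write b and φ′ for the variables of the second factor, and put δ=a+b. Since s(r_i)s(N−1−r_i)=N, the left side of the proposition is, up to a constant of modulus one,
$$N\sum\omega^{-\varphi\cdot h-\varphi'\cdot h'}\prod_i\frac{p^{i\delta_i}\,\zeta^{\delta_i\sigma_i(\nu)/2}\,\zeta^{(a_i-b_i)w_i}}{s(a_i)s(b_i)s(\varphi_i)s(\varphi_i')} .$$
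The conditions of summation are δ_i=N−1−ν_i, |a|=|b|=N−1 and 2|φ|≡2−d mod N. On φ and φ′ they amount to (5).

We have σ_i(ν)=(2i−1)(N−1)−σ_i(δ) and |δ|=2N−2. Therefore Σδ_iσ_i(ν)/2 equals (N−1)Σiδ_i plus a constant. As pζ^{N−1}=1, the first two phases multiply to a constant.

Finally, replace the factor N and the condition |a|=|b| by Σ_{z∈ℤ/N}ζ^{z(|a|−|b|)}. This is valid because |a|−|b| is even and has modulus less than 2N. The sums over a_i+b_i=δ_i now separate, and each is (2). ∎

## 5. Proof of Theorem B

### An exact formula

Cut Γ at an edge e₀ with ends u,v and adjacent faces f,g. Compute both scalars as the matrix entry from u₀ to u₀.

A state of the planar diagram assigns a height h_x∈ℤ/N to each face x, with h_f=h_g=0. A vertical strand carries the height on its right minus the height on its left. The invariant cup is Σp^{−m}u_m⊗u_{−m}, and the cap is its transpose.

An extremum therefore contributes p^{−h} for the face on its convex side and p^{h} for the face on its reflex side. The factor p^{−κ(h)} at a vertex follows the same rule, since the vertex has d−1 convex minima and one reflex extremum. The boundary of a bounded face has two more convex extrema than reflex ones. So each face x≠f,g receives the total factor ω^{−h_x}. The reflected diagram behaves identically.

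Insert Proposition 3, so that φ and φ′ become functions on corners. Summing over h_x and h′_x gives a factor N² and the conditions
$$\sum_{c\in x}\varphi_c\equiv\sum_{c\in x}\varphi'_c\equiv-1\pmod N\qquad(x\ne f,g).$$
Each of these sums is therefore at least N−1. On the other hand, (5) and Euler's formula give
$$\sum_c(\varphi_c+\varphi_c')=(2\mathsf e-2\mathsf v)(N-1)=2(\mathsf f-2)(N-1).$$
Hence
$$\sum_{c\in x}\varphi_c=\sum_{c\in x}\varphi'_c=\begin{cases}N-1&x\neq f,g,\\0&x=f,g.\end{cases}\tag{8}$$

We have proved
$$\mathcal Y_N(\Gamma)\doteq N^{2\mathsf f-4}\sum_{\varphi,\varphi',z}\ \prod_c\frac{B_{\nu_c}(z_{v(c)}+w_c)}{s(\varphi_c)s(\varphi'_c)} .\tag{9}$$
Here v(c) is the vertex of the corner c, and there is one z∈ℤ/N for each vertex. Condition (5) holds at each vertex and (8) at each face.

### The size of the terms

Consider a nonzero term. By Lemma 1, z_{v(c)}+w_c is congruent mod N to some y_c with |y_c|≤ν_c/2. Put
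$$(\psi_c,\xi_c,\eta_c)=\frac{\pi}{N-1}\Big(\frac{\nu_c}2,\ \frac{\varphi_c-\varphi_c'}2,\ y_c\Big).$$
These vectors lie in a compact polytope independent of N, defined as follows:

- |ξ_c|, |η_c| ≤ ψ_c ≤ π/2;
- around each face, ξ sums to 0;
- around each face other than f and g, ψ sums to π, and around f and g it sums to 0;
- around each vertex, π/2−ψ sums to π.

By (1), π/N times the logarithm of the modulus of the term is Φ+O(log N/N), where
$$\Phi=\sum_c\big[\Lambda(\psi_c+\xi_c)+\Lambda(\psi_c-\xi_c)+\Lambda(\psi_c+\eta_c)+\Lambda(\psi_c-\eta_c)-\Lambda(2\psi_c)\big].$$

Place the ideal vertex e₀ of Q_Γ at ∞. The vertical faces are then f,g,u,v. At each corner c, assign ψ_c to its face and π/2−ψ_c to its vertex.

The four corners adjacent to e₀ have ψ=0. They use up the whole angle π at u and at v. After dropping them, we have an angle system on Q_Γ. Now use (3), the identity Λ(2ψ)=2Λ(ψ)−2Λ(π/2−ψ), and Lemma 2:
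$$\Phi\le\sum_c\big[4\Lambda(\psi_c)-\Lambda(2\psi_c)\big]=2\sum_c\big[\Lambda(\psi_c)+\Lambda(\tfrac\pi2-\psi_c)\big]\le2\operatorname{Vol}(Q_\Gamma).\tag{10}$$
The sum (9) has polynomially many terms, so this proves the upper bound.

### The dominant terms are positive

Equality in (10) forces ψ=ψ*. It also forces ξ_c=η_c=0 wherever ψ*_c<π/2.

By Lemma 2, the remaining corners are those at u or v that lie in a face other than f and g. Since Γ is polyhedral, no such face contains both u and v. So each face has at most one remaining corner, and the face sums of ξ force ξ=0 everywhere. Moreover, every vertex has a corner with ψ*_c<π/2, and there η_c=0.

Let D be the largest valence, and fix 0<ε<1/(4D+2). By compactness there is β>0 such that every nonzero term with Φ>2Vol(Q_Γ)−β has two properties:

- |φ_c−φ′_c|≤εN at all corners;
- |y_c|≤εN at some corner of each vertex.

For such a term, |w_c|≤DεN at every corner, and each z has a representative of modulus at most (D+1)εN. So |z_{v(c)}+w_c|<N/2 at every corner. By Lemma 1 the term is positive. All other terms together are exponentially smaller than exp(2N·Vol(Q_Γ)/π).

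### A dominant term exists

The vector (N−1)ψ*/π has face sums N−1 or 0. At a vertex of valence d its sum is (d−2)(N−1)/2, and its entries lie in [0,(N−1)/2]. All these sums and bounds are integers.

The constraint matrix is the incidence matrix of a bipartite graph, so it is totally unimodular. We can therefore round each entry up or down to obtain an integer vector φ with the same sums. Take φ′=φ and z=0. This is a term of (9) with Φ=2Vol(Q_Γ)+O(log N/N), which proves the lower bound. ∎

## 6. A positive formula for trivalent graphs

Now N may have either parity. Let Γ be a trivalent polyhedral graph or the theta graph. Let n_c be the number of strands turning at the corner c. Thus n_e=n_c+n_{c′} at each end of an edge e. Assume
$$n_e\ge N-1,\qquad1\le n_c\le N-1.\tag{11}$$

Define a triangulation 𝒯 of the sphere as follows. Its *nodes* are the vertices and faces of Γ. Its *links* are the corners, each joining a vertex to a face, and the edges of Γ, each joining two faces. Its 2𝖾 triangles correspond to the half-edges of Γ.

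Put ν_c=n_c and ν_e=2N−2−n_e. For every link ε put μ_ε=N−1−ν_ε. Then
$$\mu_\varepsilon\ge0,\qquad\text{and the }\mu_\varepsilon\text{ sum to }N-1\text{ around each triangle.}\tag{12}$$

Fix a triangle τ=(v₀,f,g), belonging to an edge e₀. A *discrete angle system* assigns integers a_{ε,x}≥0 to the two ends x of each link ε not in τ. They must sum to μ_ε on each link, to N−1 at each node outside τ, and to 0 at each node of τ.

**Proposition 4.** The following limit exists and satisfies
$$\langle\Gamma\rangle^\circ:=\lim_{q\to\zeta}\frac{[N]^{\mathsf e-1}\langle\Gamma\rangle}{\prod_e[n_e+1]}\ \doteq\ N^{\mathsf e-1}\sum_a\prod_{\varepsilon,x}\frac1{s(a_{\varepsilon,x})},$$
where the sum runs over all discrete angle systems.

*Proof.* **Step 1: a height model.** We use the standard height representation of the Temperley–Lieb category. Regions carry integers H that differ by ±1 across each strand. A cup or cap has weight t^{(H_in−H_out)/2}, where t^{1/2}=iq^{1/2}. A loop then has value −q−q⁻¹.

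The states on n parallel strands are paths γ=(H₀,…,H_n). For fixed end heights put
$$\chi(\gamma)=q^{-(H_1+\dots+H_{n-1})/2}.$$
Comparing two paths that differ at one place shows that χ spans the common kernel of the caps. The Jones–Wenzl projector is symmetric, so its entries are χ(γ)χ(γ′)/Z_n, where
$$Z_n=\sum_\gamma\chi(\gamma)^2=q^{-(n-1)(H_0+H_n)/2}{n\brack (n+H_0-H_n)/2}.$$

Cut e₀ open and remove its projector. The remaining tangle acts on χ by a scalar λ, and ⟨Γ⟩=Δ_{n_{e₀}}λ.

To compute λ, feed in χ at one end and fix one output path at the end next to v₀. This fixes the heights of f, of g and of the central region of v₀. Choose these three heights in {0,1}. The parity of every other height is then determined.

Count extrema as in §5. A bounded region that meets b gaps between adjacent legs of projectors, or of the input, has weight t^{H(1−b/2)}. We have b=0 for a face, b=3 for the central region of a vertex, and b=2 between parallel strands.

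Summing over the heights between the parallel strands at a corner gives Z_{n_c}. Hence, up to a monomial in i and q^{1/2},
$$\lambda=\sum_H\ \prod_{\text{faces }x}t^{H_x}\prod_{\text{vertices }x}t^{-H_x/2}q^{-3H_x/2}\ \prod_cZ_{n_c}\prod_eZ_{n_e}^{-1}.$$
The nodes and links of τ are omitted from these products.

**Step 2: the limit.** Put h=H/2. Each h_x ranges over a fixed coset of ℤ. Let y_ε be the difference of h along the link ε.

Consider an edge with label n, and put k=n/2+y. Since N≤n+1≤2N−1, the only factor of [n+1]! that vanishes at ζ is [N]. Using s(k)s(N−1−k)=N, we find
$$\frac{[N]}{[n+1]{n\brack k}}=\frac{[N]\,[k]!\,[n-k]!}{[n+1]!}\ \longrightarrow\ (-1)^{\mu_e}{\nu_e\brack \nu_e/2+y}_{q=\zeta}.$$
The limit is zero when |y|>ν_e/2. It follows that
$$\langle\Gamma\rangle^\circ\doteq\sum_h\prod_{x\notin\tau}\zeta^{k_xh_x}\prod_{\varepsilon\notin\tau}{\nu_\varepsilon\brack\nu_\varepsilon/2+y_\varepsilon}_{q=\zeta}.\tag{13}$$
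At a vertex, k_x=−N−1−Σn_c. At a face, k_x=2N+2+Σn_e−Σn_c. In both cases
$$k_x\equiv2+\sum_{\varepsilon\ni x}\mu_\varepsilon\pmod{2N}.\tag{14}$$

**Step 3: reduce the heights mod N.** Replace each binomial in (13) by B_{ν_ε}(y_ε). By Lemma 1 and (14), the new summand is N-periodic in each h_x. We claim that its sum over heights mod N equals (13).

In a nonzero term, each y_ε has a unique representative mod N of modulus at most ν_ε/2. On τ the chosen heights already satisfy this bound. Around any triangle, the oriented sum of these representatives is divisible by N. By (12) it has modulus at most N−1, so it is zero.

The sphere is simply connected. The representatives are therefore the differences of a unique height function with the given values on τ. This gives a bijection with the nonzero terms of (13), which proves the claim.

**Step 4: Fourier transform.** Expand each B by (2). By (14), the exponent of ζ^{h_x} becomes 2+2Σ_εa_{ε,x} mod 2N. Summing over h_x gives N times a fixed unit, together with the condition Σ_εa_{ε,x}≡−1 mod N.

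There are 𝗏+𝖿−3=𝖾−1 nodes outside τ, and each has angle sum at least N−1. By (12), the μ_ε on links outside τ sum to exactly (𝖾−1)(N−1). So each node outside τ has sum N−1, and the nodes of τ have sum 0. ∎

## 7. Proof of Theorem C

### The geometry

Let Q be the convex hull of the points where the edges of 𝒫 meet the unit sphere. It is obtained from 𝒫 by cutting off each vertex along the plane through the nearest such point on each of its three edges. So Q is a convex ideal polyhedron dual to 𝒯, except that edges with α_e=0 are collapsed to points.

For a vertex v of 𝒫, let Π_v be the ideal prism, possibly degenerate, spanned by the ideal endpoints of the three edges at v. Reflection in the polar plane of v exchanges the two endpoints of each of these edges. The part of Q beyond that plane is therefore half of Π_v. Hence
$$\operatorname{Vol}(\mathcal P^{tr})=\operatorname{Vol}(Q)-\tfrac12\sum_v\operatorname{Vol}(\Pi_v).\tag{15}$$

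At each end of an edge e, the angle α_e and the dihedral angles of Q at the two adjacent corners sum to π. This also holds when α_e=0, because the two faces along e then give parallel sides of the cusp section.

The three such equations at a vertex determine its three corner angles. We know that πμ_e/N→α_e. By (12), each πμ_c/N therefore tends to the corresponding dihedral angle of Q, which lies in (0,π). In particular (11) holds for large N.

### The growth of ⟨Γ⟩°

Place the ideal vertex corresponding to τ at ∞. After scaling by π/N, every limit point of discrete angle systems is an angle system on Q. There are two degenerate cases to check.

- A link with α_e=0 carries zero angles in the limit and can be dropped.
- If α_{e₀}=0, the face u of Q at the other end of e₀ is also vertical. The links uf and ug give u two angles with sum π. Their Λ-values cancel, and the third angle at u is zero.

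Proposition 4, estimate (1) and Lemma 2 now give
$$\limsup_{N\to\infty}\frac\pi N\log|\langle\Gamma\rangle^\circ|\le\operatorname{Vol}(Q).$$

All terms in Proposition 4 are positive. For the reverse inequality it suffices to find discrete angle systems whose rescalings tend to ψ*.

On links meeting a vertical face the integer values are forced. They are nonnegative for large N and have the correct limits. On the other links with α_e=0, split μ_e=o(N) arbitrarily.

The remaining links form a connected graph on the finite faces, because the projections of these faces tile a convex polygon. On these links ψ* is strictly positive. Choose a spanning tree. On each link off the tree, choose an integer splitting of μ_ε within o(N) of Nψ*/π. Then solve the node equations along the tree, starting from the leaves. The last equation holds by the count in Step 4 above.

The resulting values are integers within o(N) of Nψ*/π, so they are nonnegative for large N. Therefore
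$$\frac\pi N\log|\langle\Gamma\rangle^\circ|\longrightarrow\operatorname{Vol}(Q).\tag{16}$$

### The growth of θ_v°

Since v is hyperideal, its three angles α_e sum to less than π. For large N the theta graph has exactly one discrete angle system. Its entries outside τ are the three μ_e, the three μ_c, and (N−1−Σμ_e)/2.

If the three α_e are positive, the limit of this system is the unique angle system of Π_v. Lemma 2 then shows that the sum of its seven Λ-values is Vol(Π_v). By continuity this identity also holds when some α_e vanish. Thus
$$\frac\pi N\log|\theta_v^\circ|\longrightarrow\operatorname{Vol}(\Pi_v).\tag{17}$$

### Conclusion

The map ev_N is multiplicative, and log|ev_N[k]|=O(log N) for 1≤k<2N. The numbers ⟨Γ⟩° and θ_v° are nonzero for large N. Hence
$$\log|\operatorname{ev}_N\langle\Gamma\rangle^U|=\log|\langle\Gamma\rangle^\circ|-\tfrac12\sum_v\log|\theta_v^\circ|+O(\log N).$$
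Equations (15), (16) and (17) complete the proof. ∎
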